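\documentclass[12pt]{amsart}

\usepackage[mathscr]{eucal}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cc}{\curvearrowright}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\hR}{h^{\mathrm{Rok}}}
\newcommand{\hWP}{h^{\mathrm{WP}}}
\newcommand{\wt}[1]{\widetilde{#1}}

\begin{document}
\title{Superrigidity, orbit equivalence, and Rokhlin entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 37A20, 37A35}

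\begin{abstract}
Bowen and Tucker-Drob conjectured that entropy is an orbit equivalence invariant for the free ergodic actions of any group whose Bernoulli extensions are cocycle superrigid for countable targets. We disprove this for Rokhlin entropy.

We construct such a group, with no nontrivial finite normal subgroup, and two free ergodic actions of it which have the same orbits and whose Rokhlin entropies are $0$ and $\infty$. There are finitely presented examples in which one entropy is $0$ and the other is as large as desired.

The proof has two parts: a cocycle superrigidity theorem proved by means of an entropy inequality, and a lower bound for Rokhlin entropy which uses no sofic models.
\end{abstract}

\maketitle

\section*{Introduction}
Acting groups are countable, probability spaces are standard, logarithms are natural, and null sets are ignored. We treat a partition as a measurable function with countably many values. If a group acts on $\Omega$ and $W$ is a function on $\Omega$, then we write
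\[
W_g(\omega):=W(g^{-1}\omega),\qquad W_S:=(W_g)_{g\in S}
\]
for a group element $g$ and a set $S$ of group elements. Thus $(W_g)_{g'}=W_{g'g}$.

\subsection{Superrigidity and entropy}
The {\bf Rokhlin entropy} $\hR(G\cc X)$ of an ergodic probability measure preserving (p.m.p.) action is the infimum of the Shannon entropies of its generating partitions \cite{Se19}. For free actions of amenable groups it is the Kolmogorov--Sinai entropy.

Orbit equivalence does not preserve entropy in general. All free ergodic actions of an infinite amenable group are orbit equivalent \cite{OW80}, and so are all nontrivial Bernoulli shifts over a given free group \cite{Bo11}. Popa's cocycle superrigidity theorems \cite{Pop07,Pop08} exclude this behavior for Bernoulli shifts over many other groups. Bowen and Tucker-Drob \cite{BTD22} made their conclusion into a definition.

\begin{definition}\label{def:BS}
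A group $G$ is {\bf Bernoulli $\mathscr{G}_{\mathrm{dsc}}$-superrigid} if the following holds for each p.m.p.\ action $G\cc Y$ and each countable group $L$: any measurable $L$-valued cocycle of the product action $G\cc Y\times[0,1]^G$ is cohomologous to a cocycle which depends only on the $Y$-coordinate.
\end{definition}

They proved that this property is a measure equivalence invariant. They also introduced the {\bf Weak Pinsker entropy} $\hWP$ of an action, which is the supremum of the base entropies of the Bernoulli shifts that split off from it as direct factors. They showed that $\hWP$ is an orbit equivalence invariant for free ergodic actions of Bernoulli $\mathscr{G}_{\mathrm{dsc}}$-superrigid groups, and they conjectured that the same is true of entropy in general. The conjecture leaves the notion of entropy unspecified, and \cite{BTD22} names Rokhlin entropy and sofic entropy as the open cases. Our main theorem settles the first of these.

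\begin{theorem}\label{thm:main}
There is a Bernoulli $\mathscr{G}_{\mathrm{dsc}}$-superrigid group $\Lambda$, with no nontrivial finite normal subgroup, which has two essentially free ergodic p.m.p.\ actions with the same orbits, one of Rokhlin entropy $0$ and the other of Rokhlin entropy $\infty$.

Moreover, for each $M<\infty$ there is a finitely presented group with the same properties, except that the second entropy is only asserted to be at least $M$.
\end{theorem}

So even the existence of a generating partition of finite entropy is not preserved by orbit equivalence over superrigid groups. The orbit equivalence in Theorem \ref{thm:main} is explicit and its cocycles are bounded. Combining the construction with the invariance of $\hWP$ gives the following.

\begin{corollary}\label{cor:WP}
There is a Bernoulli $\mathscr{G}_{\mathrm{dsc}}$-superrigid group having a free ergodic action with $\hWP=0$ and $\hR=\infty$.
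\end{corollary}

By Seward's factor theorem \cite{Se20} such an action factors onto every Bernoulli shift, yet no nontrivial Bernoulli shift is a direct factor of it.

\begin{remark}
We do not settle the conjecture for sofic entropy, since our lower bound is not obtained by counting microstates. Our groups are virtually torsion-free but contain involutions, and they do not have property (T). We prove their superrigidity for countable targets, which is the hypothesis of the conjecture, and not for all targets in Popa's class $\mathscr{U}_{\mathrm{fin}}$.
\end{remark}

\subsection{Earlier work}
Entropy relative to a factor which determines the orbit cocycles is an orbit equivalence invariant, by Rudolph and Weiss \cite{RW00} for amenable groups and by Seward \cite{Se19} for Rokhlin entropy in general. Invariance under bounded, integrable or Shannon orbit equivalence was proved for several notions of entropy and classes of groups by Austin \cite{Au16}, Kerr and Li \cite{KL21}, and Bowen and Lin \cite{BL22}. Free group actions whose Weak Pinsker entropy is smaller than their Rokhlin entropy were found by Bowen \cite{Bo22} and, using parity check codes, by Austin, Bowen and Shriver \cite{ABS23}.

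Our groups are built from amalgams $A*_J(J\times\Z)$ with $A$ free. This form is taken from OpenAI's example of a group without fixed price \cite{OAI26}. So is the observation that cocycles which are trivial on $J$ are the solutions of a system of equations indexed by $A$. We use a different subgroup $J$, for which the system is overdetermined, and we use none of the results of \cite{OAI26}. Our actions are close relatives of the quotients of Bernoulli shifts by global symmetries studied by Popa \cite{Pop06}, whose sofic entropy was related to cost and Betti numbers by Gaboriau and Seward \cite{GS19}.

\subsection{The ingredients of the proof}
Let $G=A*_J(J\times\Z)$. The subgroup $J$ is chosen so that the solutions over $\F_2$ of the system just mentioned form a parity check code $X$ with twice as many checks as bits. The code carries a tautological $\F_2$-valued cocycle, and our two actions live on $X\times\F_2$ and differ by a twist along this cocycle. It is easy to see that the twisted action has entropy zero (\S\ref{sec:groups}). Two things remain, and both are deduced from one inequality for a version of Bowen's $f$-invariant functional \cite{Bo10a} (\S\ref{sec:prelim}).

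The first is that $G$ is superrigid (\S\ref{sec:SR}). Popa's theorem untwists a cocycle on $J\times\Z$. What is left is a factor of an i.i.d.\ process which solves the overdetermined system. The entropy inequality for such factors \cite{Bo10b,BS18} rules out nontrivial solutions of finite entropy, and a truncation argument shows that every solution has finite entropy.

The second is that $G\cc X$ has large Rokhlin entropy (\S\ref{sec:lower}). Given a generating partition of small entropy, we enlarge continuously the window through which it is observed. The information gained about one site of the code must at some moment take a prescribed small value. At that moment the checks are of almost no help, because of a spectral gap, so nearly all of this information has to be paid for by the partition. This is modeled on the gap between iterative and optimal decoding of sparse codes \cite{RU08}. Since $G$ is not free, we run the argument on nilpotent-by-free quotients of $G$. There an invariant order converts information about a whole coset of the nilpotent subgroup into a function of one site, much as monotone expanders yield dimension expanders \cite{DS11}.

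\setcounter{tocdepth}{1}
\tableofcontents

\section{The groups and their actions}\label{sec:groups}

\subsection{The groups}
Fix a nonempty set $R$ of integers, each at least $48$. For each $r\in R$ take a {\bf block} of letters
\[
x_l\quad(1\le l\le r),\qquad\qquad p_{j,l}\quad(1\le j\le 2r,\ 2\le l\le r),
\]
which we call $x$-letters and $p$-letters. Different blocks are disjoint. We will work with one block at a time, so we leave $r$ out of the notation. Let $A$ be the free group on the letters of all the blocks. In each block put $p_{j,1}=p_{j,r+1}:=1$ and
\[
\gamma_{j,l}:=x_l^{-1}p_{j,l}^{-1}p_{j,l+1}\qquad(1\le j\le 2r,\ 1\le l\le r).
\]
Then
\begin{equation}\label{eqn:prefix}
x_1\gamma_{j,1}x_2\gamma_{j,2}\cdots x_l\gamma_{j,l}=p_{j,l+1}\qquad (1\le l\le r),
\end{equation}
and in particular this product is $1$ when $l=r$. Let $J\le A$ be generated by the elements $\gamma_{j,l}$ of all the blocks. By \eqref{eqn:prefix}, $A$ is generated by $J$ and the $x$-letters. The group $J$ is nonamenable, being a free group in which $\gamma_{1,1}$ and $\gamma_{2,1}$ do not commute. Define
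\[
G:=A*_J(J\times\langle t\rangle),\qquad \Lambda:=G\rtimes\langle s\rangle,
\]
where $t$ has infinite order, $s$ has order two, $s$ centralizes $A$, and $sts=t^{-1}$. Both groups are finitely presented when $R$ is finite.

\begin{lemma}\label{lem:normal}
The group $\Lambda$ has no nontrivial finite normal subgroup.
\end{lemma}

\begin{proof}
Since $G$ is torsion-free, such a subgroup would meet $G$ trivially, so it would contain an element of $Gs$ centralizing $G$. Then $s$ would act on $G$ by an inner automorphism. But $s$ negates the homomorphism $G\to\Z$ which kills $A$ and sends $t$ to $1$.
\end{proof}

\subsection{The code}
Let $\Gamma$ be a group containing $A$. We let $X_\Gamma$ be the compact group of all $z\in\prod_{r\in R}(\F_2^r)^\Gamma$ whose component $(z^1,\dots,z^r)$ in each block satisfies
\begin{equation}\label{eqn:check}
\sum_{l=1}^r z^l(gp_{j,l})=0\qquad(g\in\Gamma,\ 1\le j\le 2r).
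\end{equation}
We give $X_\Gamma$ its Haar measure and the action $(gz)(g'):=z(g^{-1}g')$. Different blocks are independent. The restrictions of $z$ to different cosets $gA$ are independent, and each is a translated copy of $X_A$. Once a block has been fixed, we let $\zeta=(\zeta^1,\dots,\zeta^r):X_\Gamma\to\F_2^r$ be the function $\zeta^l(z):=z^l(1)$, so that $\zeta^l_g(z)=z^l(g)$.

\begin{lemma}\label{lem:primitive}
The formula $z^l(g):=\sigma(gJ)+\sigma(gx_lJ)$ defines a continuous, equivariant, surjective homomorphism $\F_2^{\Gamma/J}\to X_\Gamma$. Every element of its kernel is constant on $A/J$.
\end{lemma}

\begin{proof}
We have $gp_{j,l}x_lJ=gp_{j,l+1}J$, so the sum in \eqref{eqn:check} telescopes to $0$. The last statement holds because $J$ and the $x$-letters generate $A$. It is enough to prove surjectivity when $\Gamma=A$. Let $z\in X_A$. Since $A$ is free, there is a function $\sigma:A\to\F_2$ such that in every block
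\[
\sigma(gx_l)=\sigma(g)+z^l(g),\qquad \sigma(gp_{j,l})=\sigma(g)+\sum_{k<l}z^k(gp_{j,k})
\]
for all $g$ and all letters $x_l$, $p_{j,l}$. The second formula also holds for $l=1$ and, by \eqref{eqn:check}, for $l=r+1$. Hence $\sigma(gp_{j,l}x_l)=\sigma(gp_{j,l+1})$ for all $g$, which says that $\sigma$ is right invariant under $\gamma_{j,l}$. So $\sigma$ is a function on $A/J$, and its image is $z$.
\end{proof}

\subsection{Cells and checks}\label{sec:cells}
Fix a block $r$ and a finite set $\mc{B}$ of letters which contains the $p$-letters of this block. Let $B\le A$ be generated by $\mc{B}$. Let $\mc{P}$ consist of the sets
\[
P_j:=\{p_{j,1},\dots,p_{j,r}\}\qquad(1\le j\le 2r)
\]
together with the sets $\{1,b\}$, where $b$ runs over the remaining letters of $\mc{B}$. The sets $gP$ with $g\in B$ and $P\in\mc{P}$ are called {\bf cells}, and the cells $gP_j$ are called {\bf checks}. Each element of $B$ lies in exactly
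\[
D:=\sum_{P\in\mc{P}}|P|
\]
cells. The bipartite incidence graph between elements and cells is a tree, because contracting each edge joining $g$ to $gP$ turns it into the Cayley graph of $B$ with respect to $\mc{B}$.

Two distinct elements of $B$ are {\bf adjacent} if they lie in a common cell. Connectedness and distance in $B$ refer to this adjacency, and a {\bf ball} is always centered at $1$. The distance is the word metric for the symmetric generating set $\{p^{-1}q : p\neq q\in P,\ P\in\mc{P}\}$. For finite $S\subseteq B$ we let $n(S)$ be the number of checks contained in $S$.

\begin{lemma}\label{lem:rank}
If $S\subseteq B$ is finite and connected, then $\zeta_S$ is uniformly distributed on the space of all configurations on $S$ which satisfy the checks contained in $S$. This space has dimension $r|S|-n(S)$.
\end{lemma}

\begin{proof}
Enumerate $B$ so that every initial segment is connected and $S$ is an initial segment. Since the incidence graph is a tree, at most one of the cells containing a given element $v$ contains an earlier element. So adding $v$ completes at most one check, and this check prescribes one coordinate of $z(v)$ and leaves the others free. This gives the dimension. It also shows that each configuration on $S$ which satisfies the checks in $S$ extends to $B$, and then by zero to an element of $X_\Gamma$.
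\end{proof}

\subsection{The two actions}
Let $X:=X_G$. For $z\in X$ choose a preimage $\sigma\in\F_2^{G/J}$ as in Lemma \ref{lem:primitive}, and define
\[
c(a,z):=\sigma(J)+\sigma(a^{-1}J)\qquad(a\in A).
\]
This does not depend on the choice of $\sigma$. It is a cocycle $A\times X\to\F_2$ which vanishes on $J\times X$ and satisfies $c(x_l^{-1},z)=z^l(1)$.

Let $\wt{X}:=X\times\F_2$ with the product measure. We define two p.m.p.\ actions of $\Lambda$ on $\wt{X}$, the {\bf untwisted action} $\cdot$ and the {\bf twisted action} $*$. In both of them
\[
s(z,\epsilon):=(z,\epsilon+1),\qquad t(z,\epsilon):=(t^{(-1)^\epsilon}z,\epsilon),
\]
while for $a\in A$
\[
a\cdot(z,\epsilon):=(az,\epsilon),\qquad a*(z,\epsilon):=(az,\epsilon+c(a,z)).
\]
The defining relations of $\Lambda$ hold in both cases. For the relations between $t$ and $J$ in the twisted action this is because $c$ vanishes on $J$.

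\begin{proposition}\label{prop:actions}
The two actions are essentially free and ergodic, and they have the same orbits.
\end{proposition}

\begin{proof}
In both actions the orbit of $(z,\epsilon)$ is $Gz\times\F_2$. All orbits of $t$ on $G/A$ are infinite, so $t$ acts on $X$ as a Bernoulli shift. Hence both actions are ergodic.

Next we show that $G\cc X$ is essentially free. Fix a block, and $B$ as in \S\ref{sec:cells}. Any two of the bits $\zeta^1_g$, $g\in G$, are independent and unbiased. This is clear if they lie in different cosets of $B$, and otherwise it follows from Lemma \ref{lem:rank} applied to a geodesic, which contains no check. Given $g\ne1$, choose $g_1,g_2,\dots$ so that the sets $\{g_nA,gg_nA\}$ are pairwise disjoint. The events $z^1(g_n)=z^1(gg_n)$ are independent and have probability $1/2$, so $gz\ne z$ almost surely.

Every element of $\Lambda$ can be written as $s^\delta a_0t^{n_1}a_1\cdots t^{n_k}a_k$ with all $n_i\ne0$, all $a_i\in A$, and $a_1,\dots,a_{k-1}\notin J$. In either action it sends $(z,\epsilon)$ to a point with first coordinate $a_0t^{\pm n_1}a_1\cdots t^{\pm n_k}a_kz$, for some choice of signs. By the normal form theorem for amalgams, the element of $G$ appearing here is nontrivial unless $k=0$ and $a_0=1$. Since $s$ has no fixed point, both actions are essentially free.
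\end{proof}

\begin{proposition}\label{prop:zero}
The function $\epsilon$ is a generating partition for the twisted action. The twisted action has Rokhlin entropy $0$ and Weak Pinsker entropy $0$.
\end{proposition}

\begin{proof}
Let $\mc{A}$ be the smallest $*$-invariant $\sigma$-algebra for which $\epsilon$ is measurable. For $a\in A$ and $\omega=(z,\epsilon)$ we have $c(a,z)=\epsilon(a*\omega)+\epsilon(\omega)$, so $c(a,\cdot)$ is $\mc{A}$-measurable. Since $a\cdot\omega=(s^{c(a,z)}a)*\omega$, the $\sigma$-algebra $\mc{A}$ is also invariant under the untwisted action. It makes $\epsilon$ and each $z^l(1)=c(x_l^{-1},z)$ measurable, and these functions generate under the untwisted action. So $\epsilon$ generates.

Now $\epsilon$ is $t$-invariant. If $E\subseteq X$ has positive measure then almost every $t$-orbit meets $E$, so $\epsilon$ can be recovered from the $t$-translates of the partition of $\wt{X}$ into $E\times\{0\}$, $E\times\{1\}$, and the rest. This partition therefore generates, and its entropy tends to $0$ with the measure of $E$.

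Finally, suppose that the twisted action is a product $X_0\times Q^\Lambda$ with a Bernoulli shift. Since $t$ is mixing on $Q^\Lambda$, the $t$-invariant function $\epsilon$ is a function on $X_0$. As $\epsilon$ generates, $Q$ is trivial.
\end{proof}

\section{Entropy preliminaries}\label{sec:prelim}

\subsection{Entropy along an amenable normal subgroup}\label{sec:h}
Let $B$, $\mc{P}$ and $D$ be as in \S\ref{sec:cells}. Let $N$ be an amenable group on which $B$ acts by automorphisms, let $N\rtimes B\cc\Omega$ be a p.m.p.\ action, and let $\mc{F}$ be an invariant sub-$\sigma$-algebra. For a finite-valued function $W$ on $\Omega$ let
\[
h(W):=\lim_n\frac{1}{|E_n|}H(W_{E_n}\mid\mc{F})
\]
be its Kolmogorov--Sinai entropy for the action of $N$ relative to $\mc{F}$. Here $(E_n)$ is a two-sided F{\o}lner sequence in $N$, and the limit does not depend on the sequence. We allow $N$ to be trivial, in which case $h(W)=H(W\mid\mc{F})$. Put
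\[
h(V\mid W):=h(V,W)-h(W),\qquad i(V;W):=h(V)-h(V\mid W).
\]
We will use the standard inequalities
\[
0\le h(V\mid W,W')\le h(V\mid W)\le H(V\mid W_N,\mc{F}).
\]
Since a conjugate of a F{\o}lner sequence is a F{\o}lner sequence, we have $h(W_g)=h(W)$ for all $g\in B$.

An {\bf algebraic past} of $N$ is a subsemigroup $\Phi$ such that $N$ is the disjoint union of $\Phi$, $\{1\}$ and $\Phi^{-1}$. If $N$ is infinite and $\Phi$ is an algebraic past, then the Pinsker formula \cite[Theorem 3.1]{HXY15} states that
\begin{equation}\label{eqn:pinsker}
h(V\mid W)=H(V\mid V_\Phi,W_N,\mc{F}).
\end{equation}

\subsection{Splittings}
For finite-valued $W$ define
\[
F(W):=\sum_{P\in\mc{P}}h(W_P)-(D-1)h(W).
\]
By subadditivity,
\begin{equation}\label{eqn:FH}
F(W)\le h(W)\le H(W).
\end{equation}
When $N$ is trivial and all cells have two elements, $F$ is the functional used by Bowen to define the $f$-invariant, and the next lemma is his monotonicity under splittings \cite{Bo10a}.

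\begin{lemma}\label{lem:split}
Let $V$ and $W$ be finite-valued, with $V$ measurable with respect to $\sigma(W)\vee\mc{F}$. If $u\in B$ is adjacent to $1$ then $F(W,V_u)\le F(W)$. Consequently $F(W,V_S)\le F(W)$ for every ball $S$.
\end{lemma}

\begin{proof}
Write $u=p^{-1}q$ with $p,q\in P\in\mc{P}$. Let $W':=(W,V_u)$ and $\Delta:=h(W')-h(W)$. For each $P'\in\mc{P}$ we have
\[
h(W'_{P'})-h(W_{P'})\le\sum_{p'\in P'}h(V_{p'u}\mid W_{P'}).
\]
There are $D$ terms on the right as $P'$ varies. Each is at most $h(V_{p'u}\mid W_{p'})=\Delta$. The term with $P'=P$ and $p'=p$ is $h(V_q\mid W_P)=0$. So the first sum in the definition of $F$ increases by at most $(D-1)\Delta$, and $F(W')\le F(W)$.

For the last statement, add the functions $V_g$, $g\in S$, in order of distance from $1$. Each $g\ne1$ is of the form $ug'$ with $u$ adjacent to $1$ and $g'$ closer to $1$, and then $V_g=(V_{g'})_u$.
\end{proof}

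\begin{lemma}\label{lem:markov}
Let $\xi$ be finite-valued, and suppose that there are constants $\kappa,\kappa'$ with
\begin{equation}\label{eqn:linear}
h(\xi_S)=\kappa|S|-\kappa'n(S)\quad\text{for every finite connected }S\subseteq B.
\end{equation}
Then $F(\xi_S)=F(\xi)$ for every ball $S$.
\end{lemma}

\begin{proof}
Directly from \eqref{eqn:linear} we get $F(\xi)=\kappa-2r\kappa'$. Let $T\subseteq B$ be finite, nonempty and connected. The elements of $T$ and the cells meeting $T$ span a subtree of the incidence tree, with $D|T|$ edges. The number of cells of the form $gP$ which meet $T$ is $|TP^{-1}|=|PT^{-1}|$. Therefore
\begin{equation}\label{eqn:euler}
\sum_{P\in\mc{P}}|PT^{-1}|-(D-1)|T|=1.
\end{equation}

Let $S$ be the ball of radius $\ell\ge1$, and let $S_j:=\{g:gP_j\subseteq S\}$. Then $S_j^{-1}$ is the set of elements within distance $\ell$ of every point of $P_j$. This is the set of elements within distance $\ell-1$ of some point of $P_j$, so it is nonempty and connected. Next, let $P\in\mc{P}$. The set $PS$ is connected, and every check contained in $PS$ is contained in $pS$ for some $p\in P$. Indeed, this is clear for $P$ itself, and all the points of any other cell have the same nearest point in $P$. Hence $n(PS)=\sum_j|PS_j|$, while $n(S)=\sum_j|S_j|$. Applying \eqref{eqn:euler} to $T=S=S^{-1}$ and to each $T=S_j^{-1}$ gives
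\[
F(\xi_S)=\sum_{P\in\mc{P}}h(\xi_{PS})-(D-1)h(\xi_S)=\kappa-2r\kappa'.\qedhere
\]
\end{proof}

Both halves of the proof of Theorem \ref{thm:main} rest on the next inequality.

\begin{proposition}\label{prop:key}
Let $\xi$ satisfy \eqref{eqn:linear}. Let $W$ be finite-valued and measurable with respect to $\sigma(\xi_{NS})\vee\mc{F}$ for some ball $S$. Then
\[
F(W)\ge i(\xi;W)-\sum_{P\in\mc{P}}d_P,\qquad\text{where}\quad d_P:=|P|\,i(\xi;W)-i(\xi_P;W_P).
\]
Moreover, $d_P\le0$ whenever $h(\xi_P)=|P|h(\xi)$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:split}, the hypothesis on $W$, and Lemma \ref{lem:markov},
\[
F(\xi,W)\ge F(\xi_S,W)=F(\xi_S)=F(\xi).
\]
Therefore
\[
F(W)\ge F(W)+F(\xi)-F(\xi,W)=\sum_{P\in\mc{P}}i(\xi_P;W_P)-(D-1)\,i(\xi;W),
\]
which is the stated inequality. The last assertion follows from $h(\xi_P\mid W_P)\le|P|h(\xi\mid W)$.
\end{proof}

\section{Superrigidity}\label{sec:SR}

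\subsection{Overdetermined systems}
Fix a block $r$, and let $B$ be generated by its $p$-letters alone, so that $\mc{P}=\{P_1,\dots,P_{2r}\}$. Let $B\cc Y$ be any p.m.p.\ action, let $\Omega:=Y\times[0,1]^B$, and let $\mc{F}$ be the $\sigma$-algebra of $Y$. For partitions $V^1,\dots,V^r$ of finite entropy relative to $\mc{F}$, write
\[
C(V^1,\dots,V^r):=\sum_{l=1}^rH(V^l\mid\mc{F})-H(V^1,\dots,V^r\mid\mc{F}).
\]
This is the average over $y\in Y$ of the Kullback--Leibler divergence of the conditional joint law from the product of its marginals. In particular, it does not increase when the $V^l$ are coarsened. The following is a relative form of the entropy inequality for factors of i.i.d.\ processes \cite{Bo10b,BS18}.

\begin{lemma}\label{lem:fiid}
If $W^1,\dots,W^r$ are partitions of $\Omega$ of finite entropy relative to $\mc{F}$, then
\[
\sum_{j=1}^{2r}C(W^1_{p_{j,1}},\dots,W^r_{p_{j,r}})\le\sum_{l=1}^rH(W^l\mid\mc{F}).
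\]
\end{lemma}

\begin{proof}
Take $N$ to be trivial in \S\ref{sec:prelim}. Then $F(W)$ makes sense for every partition $W$ with $H(W\mid\mc{F})<\infty$, and
\[
F(W)=H(W\mid\mc{F})-\sum_jC(W_{p_{j,1}},\dots,W_{p_{j,r}}).
\]
It suffices to show that $F(W)\ge0$, since we may then take $W=(W^1,\dots,W^r)$ and coarsen.

Let $\xi$ be a finite-valued function of the identity coordinate of $[0,1]^B$. It satisfies \eqref{eqn:linear} with $\kappa'=0$. So Proposition \ref{prop:key} gives $F(W)\ge0$ when $W$ is finite-valued and measurable with respect to $\sigma(\xi_S)\vee\mc{F}$ for some such $\xi$ and some ball $S$. These partitions are dense for the pseudometric $H(W\mid W',\mc{F})+H(W'\mid W,\mc{F})$: first pass to a finite coarsening, and then approximate in measure. Since $F$ is continuous for this pseudometric, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:system}
Let $Z^1,\dots,Z^r$ be countable-valued measurable functions on $\Omega$. Suppose that for each $j$, each one of the functions $Z^1_{p_{j,1}},\dots,Z^r_{p_{j,r}}$ is measurable with respect to the $\sigma$-algebra generated by $\mc{F}$ and the other $r-1$. Then every $Z^l$ is $\mc{F}$-measurable.
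\end{proposition}

\begin{proof}
The main point is the following.

\begin{claim}\label{claim:finite}
Each $H(Z^l\mid\mc{F})$ is finite.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:finite}]
Let $\iota^l$ be the conditional information function of $Z^l$, that is, minus the logarithm of the conditional probability given $\mc{F}$ of the value taken by $Z^l$. Then $\iota^l$ is finite almost everywhere and $\E\,\iota^l=H(Z^l\mid\mc{F})$. Let $M_j:=\max_l\iota^l_{p_{j,l}}$.

Fix $\lambda>0$. Let $W^l$ be equal to $Z^l$ where $\iota^l\le\lambda$, and to a new symbol $\diamond$ elsewhere. Given $y\in Y$, it takes finitely many values, and
\begin{equation}\label{eqn:trunc1}
H(W^l\mid\mc{F})\le\E[\iota^l1_{\{\iota^l\le\lambda\}}]+1.
\end{equation}

Fix $j$ and a typical $y$. Let $\mu$ be the conditional law of $(W^1_{p_{j,1}},\dots,W^r_{p_{j,r}})$, let $\mu_1,\dots,\mu_r$ be its marginals, and let $\nu$ be their product. Let $\Sigma$ be the set of tuples in the support of $\mu$ which do not contain $\diamond$. By hypothesis, a tuple in $\Sigma$ is determined by any $r-1$ of its entries. Define $\phi(w):=\max_l1/\mu_l(w_l)$ for $w\in\Sigma$, and $\phi(w):=1$ otherwise. Then
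\[
\int\phi\,d\nu\le1+\sum_{l=1}^r\sum_{w\in\Sigma}\prod_{k\ne l}\mu_k(w_k)\le1+r.
\]
By Jensen's inequality, the divergence of $\mu$ from $\nu$ is at least $\int\log\phi\,d\mu-\log\int\phi\,d\nu$. The random tuple lies in $\Sigma$ exactly when $M_j\le\lambda$, and in that case $\log\phi=M_j$. Averaging over $y$ gives
\begin{equation}\label{eqn:trunc2}
C(W^1_{p_{j,1}},\dots,W^r_{p_{j,r}})\ge\E[M_j1_{\{M_j\le\lambda\}}]-\log(r+1).
\end{equation}
Put $c_r:=r+2r\log(r+1)$. By Lemma \ref{lem:fiid}, \eqref{eqn:trunc1} and \eqref{eqn:trunc2}, for every $\lambda>0$,
\[
\sum_{j=1}^{2r}\E[M_j1_{\{M_j\le\lambda\}}]\le\sum_{l=1}^r\E[\iota^l1_{\{\iota^l\le\lambda\}}]+c_r.
\]
Fix $\tau>0$ and integrate against the probability measure $\tau\lambda^{-2}\,d\lambda$ on $[\tau,\infty)$. For $u\ge0$ the integral of $u1_{\{u\le\lambda\}}$ is $\min(u,\tau)$, so
\[
\sum_{j=1}^{2r}\E\min(M_j,\tau)\le\sum_{l=1}^r\E\min(\iota^l,\tau)+c_r.
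\]
Each term on the left is at least $\frac1r\sum_l\E\min(\iota^l,\tau)$. Hence $\sum_l\E\min(\iota^l,\tau)\le c_r$, and we let $\tau\to\infty$.
\end{proof}

We may now apply Lemma \ref{lem:fiid} to the $Z^l$ themselves. The hypothesis implies that $C(Z^1_{p_{j,1}},\dots,Z^r_{p_{j,r}})\ge H(Z^l\mid\mc{F})$ for all $j$ and $l$. Therefore
\[
2\sum_lH(Z^l\mid\mc{F})\le\sum_lH(Z^l\mid\mc{F})<\infty,
\]
and all of these entropies vanish.
\end{proof}

\subsection{Untwisting}
We use two published results. The first is that the product of a nonamenable group and an infinite group is Bernoulli $\mathscr{G}_{\mathrm{dsc}}$-superrigid. This is Popa's theorem \cite[Theorem 4.1]{Pop08}; see the introduction of \cite{BTD22} for this formulation. The second is the measure equivalence invariance of Bernoulli $\mathscr{G}_{\mathrm{dsc}}$-superrigidity \cite{BTD22}.

\begin{theorem}\label{thm:SR}
The groups $G$ and $\Lambda$ are Bernoulli $\mathscr{G}_{\mathrm{dsc}}$-superrigid.
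\end{theorem}

\begin{proof}
Since $G$ has index two in $\Lambda$, it is enough to treat $G$. Let $G\cc Y$ be a p.m.p.\ action, let $\Omega:=Y\times[0,1]^G$, let $\mc{F}$ be the $\sigma$-algebra of $Y$, and let $w:G\times\Omega\to L$ be a cocycle into a countable group. The restriction of $[0,1]^G$ to any subgroup is isomorphic to the Bernoulli shift of that subgroup with base $[0,1]$. So by Popa's theorem, after replacing $w$ by a cohomologous cocycle, we may assume that $w(g,\cdot)$ is $\mc{F}$-measurable for all $g\in J\times\langle t\rangle$.

Put $\bar w(g,\omega):=w(g^{-1},\omega)^{-1}$, so that $\bar w(gg',\omega)=\bar w(g,\omega)\bar w(g',g^{-1}\omega)$. Fix a block and let $Z^l:=\bar w(x_l,\cdot)$. By \eqref{eqn:prefix}, for each $j$ we have
\[
1=Z^1_{p_{j,1}}\,y_{j,1}\,Z^2_{p_{j,2}}\,y_{j,2}\cdots Z^r_{p_{j,r}}\,y_{j,r},
\qquad\text{where}\quad y_{j,l}(\omega):=\bar w(\gamma_{j,l},(p_{j,l}x_l)^{-1}\omega).
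\]
The functions $y_{j,l}$ are $\mc{F}$-measurable, and the equation can be solved for any one of the $Z^l_{p_{j,l}}$. By Proposition \ref{prop:system}, every $Z^l$ is $\mc{F}$-measurable.

The set of $g$ for which $w(g,\cdot)$ is $\mc{F}$-measurable is a subgroup of $G$. It contains $J$, $t$ and all the $x$-letters, so it is $G$.
\end{proof}

\section{A lower bound for Rokhlin entropy}\label{sec:lower}

The aim of this section is the following theorem.

\begin{theorem}\label{thm:lower}
For every $r\in R$ we have $\hR(G\cc X)\ge r/128$.
\end{theorem}

\subsection{Nilpotent-by-free quotients}\label{sec:nil}
Comparing presentations shows that $G=N_\infty\rtimes A$, where $N_\infty$ is the free group on the elements $t_{aJ}:=ata^{-1}$, $aJ\in A/J$. For $m\ge1$, consider the ring of polynomials over $\Z$ in noncommuting variables $T_v$, $v\in A/J$, modulo the monomials of degree greater than $m$. Let $N_m$ be the image of $N_\infty$ in the unit group of this ring under $t_v\mapsto1+T_v$. It is an infinite nilpotent group, on which $A$ acts by permuting the variables. Let
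\[
q_m:G\to\Gamma_m:=N_m\rtimes A
\]
be the quotient map. By Magnus's theorem \cite[Chapter 5]{MKS}, each nontrivial element of $N_\infty$ has nontrivial image in $N_m$ for all large $m$.

\begin{lemma}\label{lem:transfer}
Let $E\subseteq G$ be finite. For all large $m$, the law of $(z(g))_{g\in E}$ for $z\in X$ is equal to the law of $(z(q_m(g)))_{g\in E}$ for $z\in X_{\Gamma_m}$.
\end{lemma}

\begin{proof}
For large $m$, two elements of $E$ lie in the same left coset of $A$ if and only if their images do, and $q_m$ is the identity on $A$. In both spaces, distinct cosets carry independent copies of $X_A$.
\end{proof}

We will need an $A$-invariant random past for $N_m$. Let $y\in[0,1]^{A/J}$ be injective. Order the variables $T_v$ according to the values $y(v)$, and order the monomials first by degree and then lexicographically. Let $\Phi_y$ be the set of $n\in N_m\setminus\{1\}$ for which the first nonzero coefficient of $n-1$ is negative. This is the usual Magnus order. The identity
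\[
nn'-1=(n-1)+(n'-1)+(n-1)(n'-1)
\]
shows that $\Phi_y$ is an algebraic past. By construction,
\begin{equation}\label{eqn:past}
a\Phi_ya^{-1}=\Phi_{ay}\qquad(a\in A).
\end{equation}

\subsection{A spectral estimate}

\begin{lemma}\label{lem:spectral}
Let $\mc{V}$ be a countable $A$-set which admits an equivariant map to $A/J$. Fix a block $r$, and let $f^1,\dots,f^r\in L^2([0,1]^{\mc{V}})$ have mean zero. Then
\begin{equation}\label{eqn:spectral}
\sum_{j=1}^{2r}\Big\|\sum_{l=1}^rf^l_{p_{j,l}}\Big\|_2^2\le12r\sum_{l=1}^r\|f^l\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
We first construct an $A$-set $\mc{O}$ with a point $o$ fixed by $J$. Start with $o$, and for each block add distinct new points $o_l$ $(1\le l\le r)$ and $o_{j,l}$ $(1\le j\le2r,\ 2\le l\le r-1)$. Put $o_{j,1}:=o_1$ and $o_{j,r}:=o$. Define
\[
x_lo:=o_l\quad(1\le l\le r),\qquad p_{j,l}o:=o_{j,l-1},\quad p_{j,l}o_l:=o_{j,l}\quad(2\le l\le r).
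\]
Each letter is now a partial injection, and we call the resulting labeled graph the core. We have $p_{j,l}x_lo=o_{j,l}=p_{j,l+1}o$ for $1\le l\le r$, so each $\gamma_{j,l}$ fixes $o$. Complete the core to a Schreier graph $\mc{O}$ of $A$ by attaching trees. Each vertex outside the core has one parent edge, leading toward the core, and each edge outside the core is the parent edge of one of its endpoints.

Next we prove \eqref{eqn:spectral} for $f^l\in\ell^2(\mc{O})$. The operator in question is given by the $0$--$1$ matrix which has a $1$ in row $(j,v')$ and column $(l,v)$ when $v'=p_{j,l}v$. Its rows have $r$ nonzero entries and its columns have $2r$. Write it as $M'+M''$, where $M''$ consists of the entries with $l\ge2$ for which the edge from $v$ to $v'$ is the parent edge of $v$. Each column of $M''$ has at most one nonzero entry. Each row $(j,v')$ of $M'$ has at most three: one with $l=1$, and either at most two core edges ending at $v'$ or the parent edge of $v'$. By the Schur test the norm is at most $\sqrt{6r}+\sqrt r\le\sqrt{12r}$.

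Finally, there is an equivariant map $\pi:\mc{V}\to\mc{O}$, since $J$ fixes $o$. A mean zero function $f\in L^2([0,1]^{\mc{V}})$ has an orthogonal decomposition $f=\sum_Ef^{[E]}$ over the nonempty finite sets $E\subseteq\mc{V}$, in which $f^{[E]}$ depends only on the coordinates in $E$ and has mean zero in each of them. Define $\hat f\in\ell^2(\mc{O})$ by
\[
\hat f(v):=\Big(\sum_E\frac{|E\cap\pi^{-1}(v)|}{|E|}\,\|f^{[E]}\|_2^2\Big)^{1/2}.
\]
The map $f\mapsto\hat f$ is equivariant and preserves norms, and $|\langle f,f'\rangle|\le\langle\hat f,\hat f'\rangle$ by the Cauchy--Schwarz inequality. Expanding the squares in \eqref{eqn:spectral} therefore reduces it to the same inequality for $\hat f^1,\dots,\hat f^r$.
\end{proof}

\subsection{The bound over the quotients}

\begin{proposition}\label{prop:barrier}
Fix $m\ge1$ and a block $r$. Let $\alpha$ be a function on $X_{\Gamma_m}$ which depends on finitely many bits, and suppose that $H(\zeta\mid\alpha_E)<1$ for some finite $E\subseteq\Gamma_m$. Then $H(\alpha)\ge r/128$.
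\end{proposition}

\begin{proof}
Write $N:=N_m$. Choose the finite set $\mc{B}$ in \S\ref{sec:cells} so large that $NB$ contains $E$ and all the sites on which $\alpha$ depends. Let
\[
\Omega:=X_{\Gamma_m}\times[0,1]^{\Gamma_m},
\]
and let $\mc{F}$ be generated by the second factor together with all the blocks other than $r$. We use the notation of \S\ref{sec:prelim} for this action. For $S\subseteq B$, the functions $\zeta_{nS}$, $n\in N$, are independent of each other and of $\mc{F}$, because they are read from different cosets of $A$. So Lemma \ref{lem:rank} gives
\begin{equation}\label{eqn:hzeta}
h(\zeta_S)=(r|S|-n(S))\log2
\end{equation}
for finite connected $S$. That is, $\zeta$ satisfies \eqref{eqn:linear}. Assume toward a contradiction that $H(\alpha)<r/128$.

\begin{claim}\label{claim:interp}
There is a finite-valued function $W$, measurable with respect to $\sigma(\zeta_{NS})\vee\mc{F}$ for some ball $S$, such that $F(W)\le H(\alpha)$ and $i(\zeta;W)=r/32$.
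\end{claim}

\begin{proof}[Proof of Claim \ref{claim:interp}]
We have $i(\zeta;\alpha)\le H(\alpha)<r/32$. If $S$ is a ball with $E\subseteq NS$, then $h(\zeta\mid\alpha_S)\le H(\zeta\mid\alpha_E)<1$, and so $i(\zeta;\alpha_S)>r\log2-1>r/32$.

Add the elements of $S$ one at a time, as in the proof of Lemma \ref{lem:split}. At some step we find a set $S'\subseteq S$, an element $g'\in S'$, and an element $u$ adjacent to $1$, with
\[
i(\zeta;\alpha_{S'})<r/32\le i(\zeta;(\alpha_{S'},\alpha_{ug'})).
\]
Moreover $F(\alpha_{S'})\le F(\alpha)\le H(\alpha)$, by Lemma \ref{lem:split} and \eqref{eqn:FH}.

Let $U$ be the identity coordinate of $[0,1]^{\Gamma_m}$. For $\theta\in[0,1]$ let $V^\theta$ be equal to $\alpha_{g'}$ where $U<\theta$ and to a new symbol elsewhere, and put $W^\theta:=(\alpha_{S'},V^\theta_u)$. Since $U$ is $\mc{F}$-measurable, Lemma \ref{lem:split} gives $F(W^\theta)\le H(\alpha)$. If $\alpha$ takes $k$ values, then
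\[
H(V^{\theta'}\mid V^\theta,\mc{F})\le|\theta'-\theta|\log k
\]
for all $\theta,\theta'$. Hence $i(\zeta;W^\theta)$ is continuous in $\theta$, and it takes the value $r/32$. Each $W^\theta$ has the required measurability, by the choice of $B$.
\end{proof}

Fix such a $W$, put $I:=i(\zeta;W)=r/32$, and define $d_P$ as in Proposition \ref{prop:key} with $\xi=\zeta$.

\begin{claim}\label{claim:deficit}
We have $\displaystyle\sum_{j=1}^{2r}d_{P_j}\le\frac{8I^2}{r}+\frac{24I}{r}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:deficit}]
We work on $\Omega\times[0,1]^{A/J}$ with the diagonal action of $A$, and we write $y$ for the last coordinate. Let $\mc{G}$ be the $\sigma$-algebra generated by $y$, $\mc{F}$, $W_N$, and the functions $\zeta_n1_{\{n\in\Phi_y\}}$, $n\in N$. Define
\[
\mc{G}^l:=\mc{G}\vee\sigma(\zeta^1,\dots,\zeta^{l-1}),\qquad b^l:=\E[(-1)^{\zeta^l}\mid\mc{G}^l].
\]
Averaging the Pinsker formula \eqref{eqn:pinsker} over $y$ gives
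\begin{equation}\label{eqn:chain}
h(\zeta\mid W)=H(\zeta\mid\mc{G})=\sum_{l=1}^rH(\zeta^l\mid\mc{G}^l).
\end{equation}
A bit which takes its two values with probabilities $(1\pm b)/2$ has entropy at most $\log2-b^2/2$. Since $h(\zeta)=r\log2$, it follows that
\begin{equation}\label{eqn:bias}
\sum_{l=1}^r\E\,(b^l)^2\le2I.
\end{equation}

Fix $j$, and abbreviate $P:=P_j$ and $p_l:=p_{j,l}$. By \eqref{eqn:past} we have $p_l\Phi_{p_l^{-1}y}=\Phi_yp_l$. So the translate $p_l\mc{G}$ is generated by $y$, $\mc{F}$, $W_{Np_l}$, and the functions $\zeta_{np_l}$ with $n\in\Phi_y$. The point is that the same past $\Phi_y$ appears for every $l$. Applying \eqref{eqn:pinsker} to $\zeta_P$ and $W_P$, we obtain
\[
h(\zeta_P\mid W_P)=H\Big(\zeta_P\ \Big|\ \bigvee_lp_l\mc{G}\Big).
\]
Put $\eta_l:=\zeta^l_{p_l}$, $\beta_l:=b^l_{p_l}$ and $\mc{H}:=\bigvee_lp_l\mc{G}^l$. We expose the bits $\zeta^k_{p_l}$ of $\zeta_P$ in three stages: those with $k<l$, then $\eta=(\eta_1,\dots,\eta_r)$, and then those with $k>l$. At each site $p_l$ we take the bits in increasing order of $k$. The chain rule gives
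\begin{equation}\label{eqn:three}
h(\zeta_P\mid W_P)\le H(\eta\mid\mc{H})+\sum_l\sum_{k\ne l}H(\zeta^k\mid\mc{G}^k).
\end{equation}

By \eqref{eqn:check}, the vector $\eta$ has even weight. On the vectors $v\in\F_2^r$ of even weight consider the $\mc{H}$-measurable probability distribution
\[
\nu(v):=\frac{2}{1+\prod_l\beta_l}\ \prod_l\frac{1+(-1)^{v_l}\beta_l}{2}.
\]
The last product is almost surely positive at $v=\eta$, so $\nu$ is well defined. By Gibbs' inequality,
\[
H(\eta\mid\mc{H})\le\E[-\log\nu(\eta)]=\sum_lH(\zeta^l\mid\mc{G}^l)-\log2+\E\log\Big(1+\prod_l\beta_l\Big).
\]
Together with \eqref{eqn:chain} and \eqref{eqn:three}, this yields
\[
h(\zeta_P\mid W_P)\le r\,h(\zeta\mid W)-\log2+\E\prod_l|\beta_l|.
\]
On the other hand $h(\zeta_P)=r\,h(\zeta)-\log2$, by \eqref{eqn:hzeta}. Put $f^l:=(b^l)^2\in[0,1]$. Using the inequality of arithmetic and geometric means, and $r\ge4$, we conclude that
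\[
d_{P_j}\le\E\prod_l|\beta_l|\le\E\Big(\frac1r\sum_lf^l_{p_{j,l}}\Big)^{r/2}\le\E\Big(\frac1r\sum_lf^l_{p_{j,l}}\Big)^2.
\]

By Lemma \ref{lem:primitive}, the $A$-space $\Omega\times[0,1]^{A/J}$ is a factor of $[0,1]^{\mc{V}}$, where $\mc{V}$ is the disjoint union of $\Gamma_m/J$, $\Gamma_m$ and $A/J$. The retraction $\Gamma_m\to A$ gives an equivariant map $\mc{V}\to A/J$. So Lemma \ref{lem:spectral} applies to the functions $f^l-\E f^l$, whose squared norms are at most $\E f^l$. Therefore
\[
\sum_{j=1}^{2r}d_{P_j}\le2r\Big(\frac1r\sum_l\E f^l\Big)^2+\frac{12}{r}\sum_l\E f^l,
\]
and the claim follows from \eqref{eqn:bias}.
\end{proof}

The other members of $\mc{P}$ have two elements, and for them $d_P\le0$ by \eqref{eqn:hzeta} and Proposition \ref{prop:key}. Since $I=r/32$ and $r\ge48$, that proposition and the two claims give
\[
H(\alpha)\ge F(W)\ge I\Big(1-\frac{8I}{r}-\frac{24}{r}\Big)\ge\frac I4=\frac{r}{128}.
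\]
This contradicts our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Suppose that $G\cc X$ has a generating partition $\alpha$ with $H(\alpha)<r/128$. By martingale convergence there is a finite $E\subseteq G$ with $H(\zeta\mid\alpha_E)<1$. Both strict inequalities survive if we replace $\alpha$ by a sufficiently fine finite coarsening, and then by a sufficiently good approximation in measure. So there is a function $\alpha$ which satisfies both inequalities and depends on finitely many bits, located at the sites of a finite set $E_0\subseteq G$.

Apply Lemma \ref{lem:transfer} to $\{1\}\cup E_0\cup EE_0$. For large $m$, the same function of the corresponding bits at $q_m(E_0)$ defines a function $\alpha'$ on $X_{\Gamma_m}$ with
\[
H(\alpha')=H(\alpha)<r/128,\qquad H(\zeta\mid\alpha'_{q_m(E)})=H(\zeta\mid\alpha_E)<1.
\]
This contradicts Proposition \ref{prop:barrier}.
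\end{proof}

\section{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:WP}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For any choice of $R$, the group $\Lambda$ is Bernoulli $\mathscr{G}_{\mathrm{dsc}}$-superrigid by Theorem \ref{thm:SR}, and it has no nontrivial finite normal subgroup by Lemma \ref{lem:normal}. The twisted and untwisted actions are essentially free and ergodic and have the same orbits, by Proposition \ref{prop:actions}. The twisted action has Rokhlin entropy $0$, by Proposition \ref{prop:zero}.

Let $\xi$ be a generating partition for the untwisted action, and define $\alpha(z):=(\xi(z,0),\xi(z,1))$. We have $s^\delta g\cdot(z,0)=(gz,\delta)$ for $g\in G$ and $\delta\in\{0,1\}$. So the $G$-translates of $\alpha$ at $z$ determine the $\Lambda$-translates of $\xi$ at $(z,0)$, and $\alpha$ generates for $G\cc X$. Also $H(\alpha)\le2H(\xi\mid\epsilon)\le2H(\xi)$. By Theorem \ref{thm:lower}, the untwisted action has Rokhlin entropy at least
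\[
\frac{1}{256}\sup R.
\]
Taking $R$ infinite proves the first statement. Taking $R=\{r\}$ with $r\ge\max(48,256M)$ proves the second.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:WP}]
Take $R$ infinite. The twisted action has Weak Pinsker entropy $0$, by Proposition \ref{prop:zero}. Since $\Lambda$ is Bernoulli $\mathscr{G}_{\mathrm{dsc}}$-superrigid, Weak Pinsker entropy is an orbit equivalence invariant of its free ergodic actions \cite{BTD22}. So the untwisted action has $\hWP=0$, and we have just seen that it has $\hR=\infty$.
\end{proof}

\end{document}
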